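\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\U}{\operatorname{U}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\pole}{\operatorname{pole}}
\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\ab}{|\cdot|}

\begin{document}

\title[The cuspidal range for Siegel modular groups]{The cuspidal range for the cohomology of\\ Siegel and Hilbert--Siegel modular groups}
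\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every totally real field and all large $g$, we determine the lowest and the highest degree in which a congruence subgroup of $\Sp(2g)$ can have cuspidal cohomology. Over $\Q$ the lowest degree is $\frac{7}{16}g^2+O(g)$, and it equals $\frac{7}{16}g^2-1$ when $4$ divides $g$. The non-singularity of cusp forms, used by Li and Schwermer, gives vanishing only up to about $\frac14g^2$. The main step is a bound for the gaps between the sizes of the summands in the Arthur parameter of a cohomological cusp form.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a totally real field of degree $d$. This paper concerns the degrees in which the cuspidal cohomology $H^i_{\cusp}(\Gamma,E)$ can be non-zero, where $\Gamma$ is a congruence subgroup of $\Sp(2g,F)$ and $E$ is a finite dimensional complex representation of $\Sp(2g,F\otimes\R)$. These degrees are symmetric about the middle degree $D=dg(g+1)/2$, so we put
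\[
w_F(g)=\max\{\,|i-D| : H^i_{\cusp}(\Gamma,E)\neq0\text{ for some }\Gamma\text{ and }E\,\}.
\]
Our main results compute this number.

\begin{thm}\label{T:Q}
There is a constant $g_0$ such that for all $g\geq g_0$, the number $w_\Q(g)$ and the lowest cuspidal degree $D-w_\Q(g)$ are as follows.
\[
\begin{array}{c|cccc}
g&4k&4k+1&4k+2&4k+3\\ \hline
w_\Q(g)&(k+1)^2&(k+1)^2&(k+1)^2+1&(k+1)(k+2)\\
D-w_\Q(g)&7k^2-1&7k^2+4k&7k^2+8k+1&7k^2+11k+4
\end{array}
\]
The extreme degrees occur with trivial coefficients.
\end{thm}

\begin{thm}\label{T:F}
There is a constant $g_0$, independent of $F$, such that if $d\geq2$ and $g\geq g_0$, then
\[
w_F(g)=(d-1)\lfloor g^2/4\rfloor .
\]
The extreme degrees occur with trivial coefficients.
\end{thm}

For $\GL(n)$, genericity forces a cohomological cusp form to be essentially tempered at infinity, and this confines the cuspidal cohomology to the familiar range of \cite{BW}. Cusp forms on $\Sp(2g)$ can be far from tempered. The classification of Vogan and Zuckerman \cite{VZ} gives vanishing only below degree $dg$. The best earlier bound known to us is that of Li and Schwermer \cite{LS}, which comes from the non-singularity of cusp forms \cite{Li}. The cohomological representations attached to the Levi subgroups $\U(p,q)$ with $p+q=g$ are non-singular, so that argument cannot go beyond $w_F(g)\leq d\lfloor g^2/4\rfloor$. For $d\geq2$ we will see that these representations do occur in cusp forms at all real places but one. The true obstruction is therefore global.

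To describe it, let $\pi$ be a cohomological cuspidal representation of $\Sp(2g,\A)$, and let $\psi=\boxplus_i\tau_i[b_i]$ be its Arthur parameter. Here $\tau_i$ is a self-dual cuspidal representation of $\GL(n_i,\A)$, and $\sum n_ib_i=2g+1$. We call $b_i$ the size of the summand. At a real place $v$, the representation $\pi_v$ is cohomologically induced from a group $\prod_j\U(p_j,q_j)\times\Sp(2t,\R)$. Each unitary factor belongs to a summand of size $p_j+q_j$. (See Section \ref{S:not}.)

\begin{defn}
A summand of $\psi$ is anchored if, at some real place, one of the unitary factors belonging to it is compact.
\end{defn}

Let $a(\tau_i)\leq n_i$ be the largest $a$ such that the $a$-dimensional representation of Deligne's $\mathrm{SL}(2)$ occurs in the parameter of $\tau_i$ at some finite place. The two vanishing statements are deduced from the following.

\begin{thm}\label{T:gap}
Let $\pi$ and $\psi$ be as above, and let $\tau[b]$ be a summand of $\psi$ which is not anchored. Assume one of the following:
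\begin{enumerate}
\item $b\geq4\sqrt{2g+1}$;
\item $\tau$ is a character, $b\geq3$, and $a(\tau_i)<b_i$ for all $i$.
\end{enumerate}
Then $\psi$ has a summand $\tau'[b']$ with
\[
0<b-b'\leq a(\tau)+\min\{a(\tau'),b'\}.
\]
\end{thm}

Let us compare this with earlier work. M\oe glin \cite{M1,M4} studied when a square-integrable representation is residual. For cohomological representations she obtained a criterion in terms of images of local intertwining operators and a square-integrable representation of a smaller group. The normalization of these operators by the Arthur parameter, and the special role of the summands of size $b-1$, are hers. Jiang and Liu \cite{JL} asked which global packets have no cuspidal member, and gave criteria by means of Fourier coefficients.

Our argument uses the Eisenstein series induced from $\tau\otimes\pi$ on a larger group. If the gap below $b$ is too wide, we show that this series has a pole at $s=(b-1)/2$, and that its residue can have no Arthur parameter. The device of playing local poles at all bad places against zeros of an incomplete $L$-function is due to B\"ocherer and Schulze-Pillot \cite{BS} and Roberts \cite{R}, who used doubling integrals. Takeda \cite{Tk} extended it to non-tempered representations by bounding the exponents of Jacquet modules. In our situation the exponents can be as large as $g$, and they are controlled by a convexity argument.

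We use Arthur's classification \cite{A2} throughout, so our theorems share its dependence on the twisted weighted fundamental lemma; see \cite{AGIKMS}. The constant $g_0$ is effective, but we have not computed it.

Section \ref{S:not} collects the results that we quote. Section \ref{S:exp} treats exponents in $p$-adic packets, and Section \ref{S:loc} gives lower bounds for the poles of local intertwining operators. Section \ref{S:glob} contains the proof of Theorem \ref{T:gap} and a sufficient condition for cuspidality. Theorems \ref{T:Q} and \ref{T:F} are proved in Section \ref{S:coh}.

\section{Notations and Preliminaries}\label{S:not}

Put $N=2g+1$. Normalized parabolic induction is written with $\times$ and $\rtimes$, and $S_a$ is the $a$-dimensional irreducible representation of $\mathrm{SL}(2,\C)$. We identify representations of general linear groups over local fields with their Langlands parameters. For an Arthur parameter $\psi=\boxplus_i\tau_i[b_i]$, local or global, we write
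\[
s_i=\frac{b_i-1}{2},\qquad \phi_\psi=\mathop{\boxplus}_i\big(\tau_i\ab^{s_i}\boxplus\tau_i\ab^{s_i-1}\boxplus\cdots\boxplus\tau_i\ab^{-s_i}\big).
\]

\subsection*{The discrete spectrum}
In a global parameter the summands are distinct and $\prod\omega_{\tau_i}^{b_i}=1$. The representation $\tau_i$ is symplectic if $b_i$ is even and orthogonal if $b_i$ is odd. By \cite[Theorem 1.5.2]{A2}, the discrete spectrum of $\Sp(2g,\A)$ consists of the representations $\otimes\pi_v$ with $\pi_v\in\Pi_{\psi_v}$ and $\prod_v\langle\cdot,\pi_v\rangle=\epsilon_\psi$ on the component group $\mathcal S_\psi$. Their Satake parameters are those of $\phi_\psi$. Conversely, the Satake parameters determine the cuspidal constituents of $\phi_\psi$ \cite{JS}.

If $\pi$ is cohomological, then each $\tau_i$ is regular algebraic up to a twist. It is therefore tempered at every place, by \cite[Theorem 1.2]{Ca} and quadratic base change.

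\subsection*{Real places}
For an integer $\alpha\geq1$, let $\delta_\alpha$ be the unitary self-dual discrete series of $\GL(2,\R)$ with infinitesimal character $(\alpha/2,-\alpha/2)$. If $\pi_v\in\Pi_{\psi_v}$ is cohomological, then $\psi_v$ has regular integral infinitesimal character. This means that
\begin{equation}\label{E:AJ}
\psi_v=\delta_{\alpha_1}[c_1]\boxplus\cdots\boxplus\delta_{\alpha_l}[c_l]\boxplus\varepsilon[2t+1],\qquad\varepsilon^2=1,
\end{equation}
where the sets $\{\frac{\alpha_j-c_j+1}{2},\dots,\frac{\alpha_j+c_j-1}{2}\}$ are disjoint intervals of integers greater than $t$. We call the summands in \eqref{E:AJ} the real blocks. Since only one of them involves a character, exactly one $n_i$ is odd.

By \cite{AMR}, the packet of \eqref{E:AJ} consists of the modules $A_{\mathfrak q}(\lambda)$ of this infinitesimal character with Levi subgroup $\prod_j\U(p_j,q_j)\times\Sp(2t,\R)$, for all signatures with $p_j+q_j=c_j$. We need two facts about them from \cite[Theorems 5.5 and 6.16]{VZ}. First, put
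\[
w(\pi_v)=\sum_jp_jq_j+\frac{t(t+1)}2 .
\]
Then $\pi_v$ has cohomology exactly in the degrees $\frac{g(g+1)}2-w(\pi_v)+2u$ with $0\leq u\leq w(\pi_v)$. Thus $w_F(g)$ is the maximum of $w(\pi)=\sum_{v|\infty}w(\pi_v)$ over the cohomological cuspidal $\pi$. Second, the Langlands data of $\pi_v$ consist of a discrete series of a smaller symplectic group together with
\begin{equation}\label{E:LD}
\delta_{\alpha_j}\ab^{\frac{c_j-1}2-u}\quad(0\leq u<\min\{p_j,q_j\}),\qquad\varepsilon\ab^u\quad(1\leq u\leq t).
\end{equation}

\subsection*{Finite places}
The letter $\rho$ denotes a unitary supercuspidal representation of a general linear group. The exponent of $\rho\ab^x$ is the real number $x$. A local parameter is a sum of blocks $(\rho,a,b)=\rho\boxtimes S_a\boxtimes S_b$, and $\St(\rho,a)$ is the discrete series with parameter $\rho\boxtimes S_a$. For a tempered $\tau$, we let $a(\tau)$ be the largest $a$ such that some $\rho\boxtimes S_a$ occurs in its parameter.

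Restrict a Langlands parameter $\phi$ to the Weil group by $y\mapsto(y,\operatorname{diag}(|y|^{1/2},|y|^{-1/2}))$, and let $m_\phi(\rho,x)$ be the multiplicity of $\rho\ab^x$ in this restriction. For an irreducible representation $\pi$ of a symplectic group, $m_\pi$ is this function for the parameter of $\pi$. We write $m_\psi$ for $m_{\phi_\psi}$. The following facts are in \cite[\S4]{M3}; see also \cite{X1}.
\begin{itemize}
\item If $\pi\in\Pi_\psi$, then $m_\pi=m_\psi$.
\item If $\pi\hookrightarrow\rho\ab^x\rtimes\pi'$, then $m_\pi$ is obtained from $m_{\pi'}$ by adding one copy each of $\rho\ab^x$ and $\rho^\vee\ab^{-x}$.
\end{itemize}

\subsection*{Intertwining operators}
Locally or globally, let
\[
M(s,\tau,\pi):\tau\ab^s\rtimes\pi\longrightarrow\tau^\vee\ab^{-s}\rtimes\pi
\]
be the standard intertwining operator, and put
\[
r(s,\tau,\phi)=\frac{L(s,\tau\times\phi)}{L(s+1,\tau\times\phi)}\cdot\frac{L(2s,\tau,\wedge^2)}{L(2s+1,\tau,\wedge^2)} .
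\]
For $\phi=\phi_\psi$ the first quotient telescopes to
\begin{equation}\label{E:tel}
\prod_i\frac{L(s-s_i,\tau\times\tau_i)}{L(s+s_i+1,\tau\times\tau_i)} .
\end{equation}
We write $\pole_{s_0}$ for the order of the pole at $s_0$, counted negatively for a zero. For an operator, it is the maximum over all holomorphic $K$-finite sections.

Now let the place be finite and let $\tau$ be tempered. The composite $M(-s,\tau^\vee,\pi)M(s,\tau,\pi)$ is a scalar $\nu(s,\tau,\pi)$. It has the same zeros and poles as $r(s,\tau,\phi)r(-s,\tau^\vee,\phi)$, where $\phi$ is the parameter of $\pi$ \cite[Proposition 2.3.1]{A2}. Recall that the poles of $L(z,\St(\rho,a)\times\St(\rho',a'))$ satisfy
\begin{equation}\label{E:poles}
1-\tfrac{a+a'}2\leq\operatorname{Re}z\leq0 .
\end{equation}
So if $s_0$ is real and $2s_0>a(\tau)$, the $\wedge^2$-factors are finite and non-zero at $s=\pm s_0$. The other factors form two inverse $\gamma$-factors, up to $\epsilon$-factors, and $\gamma$-factors are multiplicative. Hence for every self-dual $\phi$,
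\begin{multline}\label{E:nu}
\pole_{s_0}\big(r(s,\tau,\phi)\,r(-s,\tau^\vee,\phi)\big)\\
=\sum_{\rho\ab^x}\big(2m_\phi(\rho,x)-m_\phi(\rho,x+1)-m_\phi(\rho,x-1)\big),
\end{multline}
where the sum runs over the cuspidal support of $\tau\ab^{s_0}$, with multiplicities.

\section{Exponents in $p$-adic packets}\label{S:exp}

In this section the field is $p$-adic. A sequence $(\sigma_1,\dots,\sigma_l)$ of supercuspidal representations of general linear groups is a \emph{word} of an irreducible representation $\pi$ if
\[
\pi\hookrightarrow\sigma_1\times\cdots\times\sigma_l\rtimes\pi'
\]
for some irreducible $\pi'$. Equivalently, the iterated partial Jacquet module $\Jac_{\sigma_l}\circ\cdots\circ\Jac_{\sigma_1}(\pi)$ is non-zero \cite[\S5]{X1}. A word of length one is called an \emph{initial letter}.

Write a parameter of $\Sp(2g)$ as $\psi=\psi^+\oplus\psi^-$, where $\psi^-$ is the sum of the blocks with $a<b$. The following proposition allows us to discard $\psi^+$ when we look at large exponents.

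\begin{prop}\label{P:strip}
Let $\pi\in\Pi_\psi$. There is an embedding $\pi\hookrightarrow\sigma_1\times\cdots\times\sigma_l\rtimes\pi_1$, with $l\geq0$ and $\pi_1$ irreducible, such that
\begin{enumerate}
\item each $\sigma_j$ is supercuspidal of exponent $\geq1$;
\item $\pi_1$ has no initial letter of exponent $\geq1$;
\item $m_{\pi_1}(\rho,x)=m_{\psi^-}(\rho,x)$ for all $\rho$ and all $x\geq\sqrt{2N}$.
\end{enumerate}
\end{prop}

Its proof takes three lemmas, of which the first two are standard. Attach to a block $(\rho,a,b)$ the array of cells $(u,u')$ with $0\leq u<a$ and $0\leq u'<b$. Give the cell $(u,u')$ the entry $\rho\ab^{(a-b)/2-u+u'}$. Then $m_\psi(\rho,x)$ is the number of cells with entry $\rho\ab^x$.

\begin{lemma}\label{L:word}
Every word of $\pi\in\Pi_\psi$ is the list of entries of a sequence of distinct cells of the arrays of $\psi$, in which each cell $(u,u')$ is preceded by the cells $(u-1,u')$ and $(u,u'-1)$ of its array, when these exist.
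\end{lemma}

\begin{proof}
The representation of a general linear group attached to a sum of blocks is a product of Speh representations. Its words, read from the left, have the stated form, by \cite{KL} and the geometric lemma.

Let $\Pi$ be the sum of the members of $\Pi_\psi$ which have the same character of $\mathcal S_\psi$ as $\pi$. A word of $\pi$ does not annihilate $\Pi$. By \cite[Theorem 2.2.1]{A2} and Fourier inversion, $\Pi$ is a linear combination of endoscopic transfers of stable characters $\Theta_{\psi_1\otimes\eta}\otimes\Theta_{\psi_2}$ of groups $\Sp(2g_1)\times\SO(2g_2,\eta)$, where $\psi=\psi_1\oplus\psi_2$.

Partial Jacquet modules commute with ordinary and twisted endoscopic transfer \cite[\S6]{X1}. Under the ordinary transfer, $\Jac_\sigma$ corresponds to $\Jac_{\sigma\otimes\eta}\otimes1+1\otimes\Jac_\sigma$. So our word is a shuffle of two words, which do not annihilate $\Theta_{\psi_1\otimes\eta}$ (after twisting by $\eta$) and $\Theta_{\psi_2}$ respectively. The twisted transfer is injective on stable virtual characters, taken modulo the outer automorphism in the orthogonal case. Under it, $\Jac_\sigma$ corresponds to removing $\sigma$ on the left and $\sigma^\vee$ on the right. Hence the two words are words of the products of Speh representations attached to $\psi_1$ and $\psi_2$.
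\end{proof}

\begin{lemma}\label{L:hol}
Let $\sigma$ be an irreducible representation of $\GL(n)$ such that the exponents in its cuspidal support are all positive or all negative. Let $\pi'$ be an irreducible representation of a symplectic group with no initial letter in the cuspidal support of $\sigma^\vee$. Then $M(z,\sigma,\pi')$ is holomorphic at $z=0$.
\end{lemma}

\begin{proof}
Suppose there is a pole. The leading Laurent coefficient, followed by evaluation at the identity, maps the Jacquet module of $\sigma\rtimes\pi'$ onto $\sigma^\vee\otimes\pi'$. This map kills the functions supported in the open Bruhat cell, because for them the integral is entire. So $\sigma^\vee\otimes\pi'$ occurs in the contribution of another cell.

By \cite[Theorem 5.4]{Ta}, $\sigma^\vee$ is then a constituent of $\sigma_3^\vee\times\sigma_1\times\kappa$. Here $\sigma_1\otimes\sigma_2\otimes\sigma_3$ occurs in a Jacquet module of $\sigma$, and some $\kappa\otimes\pi''$ occurs in a Jacquet module of $\pi'$. As the cell is not open, $\sigma_1$ or $\kappa$ has positive rank. The sign condition excludes the first possibility, and the condition on initial letters excludes the second.
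\end{proof}

\begin{lemma}\label{L:convex}
Let $\pi_2$ be an irreducible representation of $\Sp(2g')$, with $g'\leq g$, which has no initial letter $\rho\ab^x$ with $|x|\geq1$. Then $m_{\pi_2}(\rho,x)=0$ for all $\rho$ and all $x\geq\sqrt{2N}$.
\end{lemma}

\begin{proof}
Fix $\rho$ and write $m(x)=m_{\pi_2}(\rho,x)$. By Lemma \ref{L:hol}, both factors of $\nu(s,\rho,\pi_2)$ are holomorphic at every real $s=x\geq1$. So \eqref{E:nu} gives
\[
m(x-1)-m(x)\geq m(x)-m(x+1)\qquad(x\geq1).
\]
Suppose that $y\geq1$ is maximal with $m(y)>0$. It follows that $m(y-j)\geq j+1$ for $0\leq j\leq\lfloor y\rfloor$. The sum of these multiplicities is greater than $y^2/2$ and at most $N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:strip}]
Choose a word $\mathbf w_+=(\sigma_1,\dots,\sigma_l)$ of $\pi$, of maximal length among those with all exponents $\geq1$. It gives an embedding satisfying (1) and (2).

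Next choose a word $\mathbf w_-$ of $\pi_1$, of maximal length among those with all exponents $\leq-1$. Let $\pi_2$ be an irreducible representation which completes it to an embedding of $\pi_1$. By maximality, $\pi_2$ has no initial letter of exponent $\leq-1$. It has none of exponent $\geq1$ either, since such a letter would commute with the letters of $\mathbf w_-$ and contradict (2). So Lemma \ref{L:convex} applies to $\pi_2$.

Fix $\rho$ and $x\geq\sqrt{2N}$. Let $n_+$ be the multiplicity of $\rho\ab^x$ in $\mathbf w_+$, and let $n_-$ be that of $\rho^\vee\ab^{-x}$ in $\mathbf w_-$. Then
\[
m_{\pi_1}(\rho,x)=n_-,\qquad m_{\psi^+}(\rho,x)+m_{\psi^-}(\rho,x)=n_++n_- .
\]
Now apply Lemma \ref{L:word} to the word $\mathbf w_+\mathbf w_-$ of $\pi$. Each cell used is joined to the corner $(0,0)$ of its array by a chain of used cells, along which the exponent changes by $\pm1$. No letter has exponent in $(-1,1)$, so the exponent of each used cell has the sign of $a-b$. Thus $\mathbf w_+$ comes from $\psi^+$ and $\mathbf w_-$ comes from $\psi^-$. Therefore
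\[
n_+\leq m_{\psi^+}(\rho,x),\qquad n_-\leq m_{\psi^-}(\rho^\vee,-x)=m_{\psi^-}(\rho,x).
\]
Both inequalities must be equalities, which proves (3).
\end{proof}

\section{On the local intertwining operators}\label{S:loc}

In this section $b\geq3$ is an integer, $s_0=(b-1)/2$, and $\tau$ is a self-dual tempered representation of $\GL(n)$ over a local field, with $nb\leq N$. For $\pi\in\Pi_\psi$ we give conditions under which
\begin{equation}\label{E:main}
\pole_{s_0}M(s,\tau,\pi)\geq\pole_{s_0}r(s,\tau,\phi_\psi).
\end{equation}

\begin{prop}\label{P:fin}
Let the field be $p$-adic. Assume that $b\geq4\sqrt N$, or that $n=1$ and $\psi=\psi^-$. Assume also that $\psi^-$ has no block $(\rho,a',b')$ with $0<b-b'\leq a(\tau)+a'$. Then \eqref{E:main} holds.
\end{prop}

\begin{proof}
Every exponent $x$ in the cuspidal support of $\tau\ab^{s_0}$ satisfies $x\geq(b-a(\tau))/2\geq1$. In particular $2s_0>a(\tau)$.

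Suppose that $b\geq4\sqrt N$. Then $a(\tau)\leq N/b\leq\sqrt N/4$, and $\sqrt N\geq4$ because $b\leq N$. So these exponents satisfy $x-1\geq\frac{15}8\sqrt N-1\geq\sqrt{2N}$. In this case we take $\pi_1$ and $\kappa=\sigma_1\times\cdots\times\sigma_l$ from Proposition \ref{P:strip}. In the other case we take $\pi_1=\pi$ and omit $\kappa$; by Lemma \ref{L:word}, the initial letters of $\pi$ then have negative exponents. In both cases \eqref{E:nu} gives
\[
\pole_{s_0}\nu(s,\tau,\pi_1)=\pole_{s_0}r(s,\tau,\phi_{\psi^-})+\pole_{s_0}r(-s,\tau,\phi_{\psi^-}).
\]

By \eqref{E:tel}, the denominator of $r(-s,\tau,\phi_{\psi^-})$ at $s=s_0$ is, apart from the $\wedge^2$-factor, the product of the values
\[
L\big(1-\tfrac{b-b'}2,\ \tau\times\St(\rho,a')\big)
\]
over the blocks of $\psi^-$. These are finite by \eqref{E:poles} and our assumption. So $r(-s,\tau,\phi_{\psi^-})$ does not vanish at $s_0$. A block of $\psi^+$ has $b'\leq\sqrt N<b$, so its factor in \eqref{E:tel} is finite and non-zero at $s_0$. Hence
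\begin{equation}\label{E:nu1}
\pole_{s_0}\nu(s,\tau,\pi_1)\geq\pole_{s_0}r(s,\tau,\phi_\psi).
\end{equation}

Since $\pi\subset\kappa\rtimes\pi_1$, the operator $M(s,\tau,\pi)$ is a restriction of the composite $A_3A_2A_1$ of the standard operators
\begin{align*}
A_1(s)&:\tau\ab^s\times\kappa\rtimes\pi_1\to\kappa\times\tau\ab^s\rtimes\pi_1,\\
A_2(s)&:\kappa\times\tau\ab^s\rtimes\pi_1\to\kappa\times\tau\ab^{-s}\rtimes\pi_1,\\
A_3(s)&:\kappa\times\tau\ab^{-s}\rtimes\pi_1\to\tau\ab^{-s}\times\kappa\rtimes\pi_1 .
\end{align*}
The exponents of $\kappa$ and of $\tau\ab^{-s_0}$ differ by at least $2$, so $A_3(s)$ and its inverse are holomorphic at $s_0$. Let $A_2'(s)$ be the operator induced from $M(-s,\tau,\pi_1)$. It is holomorphic at $s_0$ by Lemma \ref{L:hol}, because $\pi_1$ has no initial letter of exponent $\geq1$. For a section $f_s$ of $\tau\ab^s\rtimes\pi$ we have
\begin{equation}\label{E:fact}
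A_2'(s)A_3(s)^{-1}M(s,\tau,\pi)f_s=\nu(s,\tau,\pi_1)A_1(s)f_s .
\end{equation}

It remains to find a holomorphic $f_s$ such that $A_1(s)f_s$ does not vanish at $s_0$. Let $Q$ be the parabolic subgroup defining $\tau\ab^s\rtimes\pi$, and let $\overline U$ be the unipotent radical of its opposite. Up to a Weyl translation, $A_1(s)$ is given by integration over a closed subgroup $\overline U_1$ of $\overline U$. Let $\iota:\tau\otimes\pi\to\tau\otimes\kappa\otimes\pi_1$ be evaluation at the identity. Choose $\xi$ with $\iota(\xi)\neq0$, and a compact open subgroup $C$ of $\overline U$. Let $f_s$ be supported on $QC$ and equal to $\xi$ on $C$. The integral at the identity is then $\operatorname{vol}(C\cap\overline U_1)\,\iota(\xi)\neq0$ for all $s$. Now \eqref{E:main} follows from \eqref{E:nu1} and \eqref{E:fact}.
\end{proof}

For the real case we first show that different blocks do not interact.

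\begin{lemma}\label{L:real}
Let $\eta[c]$ and $\eta'[c']$ be different blocks of \eqref{E:AJ}. Let $x$ and $x'$ be real, with $|x|\leq\frac{c-1}2$ and $|x'|\leq\frac{c'-1}2$. Then $L(z+x-x',\eta\times\eta')$ is finite for all $z\geq0$, and $\eta\ab^x\times\eta'\ab^{x'}$ is irreducible. The normalized operators which exchange its two factors are holomorphic and invertible at $(x,x')$.
\end{lemma}

\begin{proof}
Write $\eta=\delta_\alpha$ and $\eta'=\delta_{\alpha'}$, with the index $0$ standing for $\varepsilon$. Since the intervals in \eqref{E:AJ} are disjoint and lie above $t$, we have $|\alpha-\alpha'|\geq c+c'$. The function $L(z,\eta\times\eta')$ is a product of factors $\Gamma_\C(z+|\alpha\pm\alpha'|/2)$, and $|\alpha-\alpha'|/2-|x-x'|\geq1$. This proves the first assertion.

In particular both values $L(1\pm(x-x'),\eta\times\eta')$ are finite, which implies irreducibility by Speh's criterion \cite[I.7]{MW1}. The normalized operator in the dominant direction is holomorphic and non-zero, hence invertible. The other one is its inverse.
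\end{proof}

\begin{prop}\label{P:real}
Let the field be $\R$, and let $\psi$ be as in \eqref{E:AJ}. Assume that $\tau[b]$ is a sum of some of its blocks, and that none of the unitary factors of $\pi$ belonging to these blocks is compact. Then \eqref{E:main} holds.
\end{prop}

\begin{proof}
Let $\phi$ be the Langlands parameter of $\pi$. By \eqref{E:LD}, each of $\phi$ and $\phi_\psi$ is the sum of a tempered parameter and of terms $\eta'\ab^x$, where $\eta'[c']$ is a block and $|x|\leq\frac{c'-1}2$. Let $\eta[b]$ be a block of $\tau[b]$. By Lemma \ref{L:real}, the terms with $\eta'\neq\eta$ contribute no pole to $L(s,\eta\times\phi)$ or $L(s,\eta\times\phi_\psi)$ at $s_0$ or $s_0+1$. Neither does the tempered part. The factor $L(s+x,\eta\times\eta)$ is finite at $s_0+1$. It has a pole at $s_0$ only for $x=-s_0$, and this pole is simple. By our assumption, $\eta\ab^{-s_0}$ occurs exactly once in $\phi$, as it does in $\phi_\psi$. Hence
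\[
\pole_{s_0}r(s,\tau,\phi)=\pole_{s_0}r(s,\tau,\phi_\psi).
\]

So it suffices to show that $R(s)=r(s,\tau,\phi)^{-1}M(s,\tau,\pi)$ does not vanish at $s_0$. We use the multiplicative properties of the normalized operators $R_{P'|P}$ of \cite[Theorem 2.1 and \S3]{A1}. Write the standard module of $\pi$ as $\sigma_1\times\sigma_2\rtimes\pi_0$. Here $\sigma_1$ is the product of the terms of \eqref{E:LD} with exponent $>s_0$, and $\sigma_2$ is the product of the others. Let $P$ and $P'$ be the parabolic subgroups, with a common Levi subgroup, which correspond to the orderings
\[
\tau\ab^s\times\sigma_1\times\sigma_2\rtimes\pi_0\qquad\text{and}\qquad\sigma_1\times\tau\ab^s\times\sigma_2\rtimes\pi_0 .
\]
Then $R_{\overline P|P}=R_{\overline P|\overline{P'}}\,R_{\overline{P'}|P'}\,R_{P'|P}$.

The terms of $\sigma_1$ come from blocks of size greater than $b$. So the two outer operators are holomorphic and invertible at $s_0$, by Lemma \ref{L:real}. The middle operator is the long operator for tempered data at a point of the closed positive chamber, so it is holomorphic and non-zero. Therefore $R_{\overline P|P}$ does not vanish at $s_0$.

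On the other hand, $R_{\overline P|P}$ is the operator induced from the long operator of the standard module, whose image is $\tau\ab^s\rtimes\pi$, followed by $R(s)$. Thus $R(s)$ does not vanish at $s_0$.
\end{proof}

\section{On the global parameters of cusp forms}\label{S:glob}

We now put the local estimates together.

\begin{proof}[Proof of Theorem \ref{T:gap}]
Suppose that there is no such $\tau'[b']$. In particular $\psi$ has no summand of size $b-1$ or $b-2$. Put $s_0=(b-1)/2\geq1$.

At a finite place $v$, a block $(\rho,a',b')$ of $\psi_v^-$ which comes from $\tau'[b']$ has $a'\leq\min\{a(\tau'),b'\}$. So Proposition \ref{P:fin} applies. At the real places Proposition \ref{P:real} applies, since $\tau[b]$ is not anchored. At almost all places, the local operator acts on the spherical vector by $r(s,\tau_v,\phi_{\psi_v})$. Hence the global operator satisfies
\[
\pole_{s_0}M(s,\tau,\pi)\geq\pole_{s_0}r(s,\tau,\phi_\psi),
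\]
where $r$ is now formed with complete $L$-functions.

We claim that the right side is positive. The $\wedge^2$-factors and the denominator of \eqref{E:tel} are evaluated in the range of absolute convergence, so they are finite and non-zero. A complete Rankin--Selberg $L$-function has no zero outside the strip $0<\operatorname{Re}z<1$, by \cite{JS,Sh} and the functional equation. The points $s_0-s_i$ lie in $\frac12\Z$, and none of them equals $\frac12$ because $b_i\neq b-1$. So no factor of the numerator vanishes at $s_0$. The factor $L(s-s_0,\tau\times\tau)$ has a pole there, and the claim follows.

Consequently the Eisenstein series on $\Sp(2g+2n)$ induced from the cuspidal representation $\tau\ab^s\otimes\pi$ of $\GL(n)\times\Sp(2g)$ has a pole at $s_0$. The only cuspidal exponent of its leading Laurent coefficient is $-s_0<0$, so this coefficient is square-integrable \cite[I.4.11]{MW2}. Therefore there is an Arthur parameter $\psi'$ with
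\[
\phi_{\psi'}=\phi_\psi\boxplus\tau\ab^{s_0}\boxplus\tau\ab^{-s_0}.
\]
For any Arthur parameter, the multiplicity of $\tau\ab^{s_0-1}$ minus that of $\tau\ab^{s_0}$ is the number of summands equal to $\tau[b-2]$. This difference is $0$ for $\psi$. It is therefore $-1$ for $\psi'$, which is impossible.
\end{proof}

In the opposite direction we need a supply of cusp forms. Part (2) of the next proposition is a special case of M\oe glin's necessary condition for being residual \cite{M1,M4}. We include a direct proof.

\begin{prop}\label{P:cusp}
Let $\psi=\boxplus_i\tau_i[b_i]$ be a parameter in which one summand is $\chi[1]$ for a character $\chi$, and all the other summands have $n_i=2$. Assume that $\psi_v$ has the form \eqref{E:AJ} at every real place. Assume also that at some finite place $\ell$ the $\tau_{i,\ell}$ are supercuspidal and pairwise non-isomorphic. Choose $\pi_v\in\Pi_{\psi_v}$ for all $v\neq\ell$, almost all of them unramified.
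\begin{enumerate}
\item There is $\pi_\ell\in\Pi_{\psi_\ell}$ such that $\pi=\otimes\pi_v$ occurs in the discrete spectrum.
\item If this $\pi$ is not cuspidal, then there is a summand $\tau_i[b_i]$, with $b_i\geq2$ and not anchored, such that at every place $\pi_v\hookrightarrow\tau_{i,v}\ab^{-s_i}\rtimes\pi_v'$ for some representation $\pi'_v$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The map $\mathcal S_\psi\to\mathcal S_{\psi_\ell}$ is an isomorphism. The packet $\Pi_{\psi_\ell}$ is the Aubert dual of a discrete $L$-packet, and every character of $\mathcal S_{\psi_\ell}$ is attached to one of its members \cite[\S6]{X2}. So we can choose $\pi_\ell$ to satisfy the multiplicity formula.

(2) A non-zero constant term along a parabolic subgroup which is as small as possible gives an embedding
\[
\pi\hookrightarrow\sigma_1\ab^{x_1}\times\cdots\times\sigma_l\ab^{x_l}\rtimes\pi_0 .
\]
Here $l\geq1$, the $x_j$ are real, and the $\sigma_j$ and $\pi_0$ are unitary cuspidal. If $\psi_0$ is the parameter of $\pi_0$, then
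\[
\phi_\psi=\phi_{\psi_0}\boxplus\mathop{\boxplus}_j\big(\sigma_j\ab^{x_j}\boxplus\sigma_j^\vee\ab^{-x_j}\big).
\]
So each $\sigma_j$ is one of the $\tau_i$. Suppose that $\tau_i$ occurs $l_i$ times; then $2l_i\leq b_i$. By Lemma \ref{L:word} at $\ell$, it occurs with the exponents $-s_i,-s_i+1,\dots,-s_i+l_i-1$, in this order. Hence all the $x_j$ are negative, and $\psi_0=\boxplus_i\tau_i[b_i-2l_i]$.

Take $i$ with $\tau_i=\sigma_1$. Then $b_i\geq2$ and $x_1=-s_i$, so only the assertion about anchoring remains. Let $v$ be real. By \eqref{E:LD} for $\psi_0$, the representation $\pi_{0,v}$ embeds in one induced from a discrete series and from terms $\tau_{j,v}\ab^x$ with $-s_j+l_j\leq x<0$, in increasing order of $x$. So $\pi_v$ embeds in an induced representation of the same kind, in which the exponents of each individual $\tau_{j,v}$ are negative and increasing.

By Lemma \ref{L:real}, terms with different $j$ commute. So we may arrange all the exponents in weakly increasing order. Then $\pi_v$ is the Langlands subrepresentation, and $\tau_{i,v}\ab^{s_i}$ is among its Langlands data. By \eqref{E:LD}, the unitary factor belonging to $\tau_i[b_i]$ at $v$ is not compact.
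\end{proof}

\section{On the cuspidal cohomology}\label{S:coh}

In this section $g$ is large, and all implied constants are absolute.

\subsection{Vanishing}

Let $\pi$ be cohomological and cuspidal. The values in Theorems \ref{T:Q} and \ref{T:F} are at least $dg^2/16$, so we may assume that $w(\pi)\geq dg^2/16$. Let $H$ be the largest size of a summand which makes a non-zero contribution to $w(\pi)$. At each real place, $\tau_i[b_i]$ contributes at most $n_ib_i^2/8$. Hence $8w(\pi)\leq dHN$, and so $H\geq g^2/(2N)\geq g/5$.

\begin{lemma}\label{L:anchor}
There is an anchored summand whose size $h$ satisfies $H-420\leq h\leq H$.
\end{lemma}

\begin{proof}
Start from a summand of size $H$. As long as the current summand is not anchored and has size at least $g/6$, pass to a smaller one by Theorem \ref{T:gap}. A step from size $b$ lowers the size by at most $N/b+\sqrt N\leq2\sqrt N$. As $g$ is large, the size stays above $g/6$ during the first $15$ steps.

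There are at most $15$ summands of size at least $g/6$, and each of them has $n_i\leq15$. So the process reaches an anchored summand within $14$ steps. By Theorem \ref{T:gap} again, each step lowers the size by at most $30$.
\end{proof}

List each $b_i$ with multiplicity $n_i$, and delete the two copies of $h$ which correspond to a compact factor $\U(h)$. The resulting multiset $\B$ has sum $N-2h$. The compact factor contributes nothing at its place, so
\begin{equation}\label{E:w}
8w(\pi)\leq2(d-1)h^2+d\sum_{b\in\B,\ b\leq H}b^2 .
\end{equation}

\begin{proof}[Proof of the upper bound in Theorem \ref{T:F}]
Assume that $w(\pi)\geq(d-1)\lfloor g^2/4\rfloor$, and put $y=g-h\geq0$. Then $\B$ has sum $2y+1$. Since $d\leq2(d-1)$, the inequality \eqref{E:w} gives
\[
g^2-1\leq h^2+\sum_{b\in\B,\ b\leq H}b^2 .
\]
The sum is at most $H(2y+1)=2hy+O(g)$, and $h^2+2hy=g^2-y^2$. Hence $y=O(\sqrt g)$. The sum is also at most $(2y+1)^2$, which gives $2gy\leq5y^2+4y+2$. For large $g$ this forces $y=0$.

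Thus $\psi=\tau[g]\boxplus\chi[1]$, and the unitary factor is compact at some real place. So $w(\pi)\leq(d-1)\lfloor g^2/4\rfloor$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{T:Q}]
Now $d=1$. Put
\[
\Delta=\sum_{b\in\B,\ b\leq H}b(H-b)+H\sum_{b\in\B,\ b>H}b\ \geq\ 0 .
\]
By \eqref{E:w} and Lemma \ref{L:anchor},
\[
\frac{g^2}2\leq8w(\pi)\leq H(N-2h)-\Delta=\frac{g^2}2-2\Big(H-\frac N4\Big)^2-\Delta+O(g).
\]
Therefore $H=N/4+O(\sqrt g)$ and $\Delta=O(g)$.

Call a size large if it exceeds $H/2$, and small otherwise. The bound for $\Delta$ shows that no element of $\B$ exceeds $H$. It also shows that the large elements are $H-O(1)$, and that the small elements have sum $O(1)$. Since $\B$ has sum $2H+O(\sqrt g)$, it has exactly two large elements.

So the $n_i$ of the large summands add up to $4$. At most one of them is odd, so they are all even. Hence there are exactly two large real blocks. One is compact of size $h$, and the other has size $H$. The small summands form a parameter of dimension $2u+1$, where $u=g-H-h=O(1)$. If $w_0$ denotes their contribution, then
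\[
w(\pi)\leq\lfloor H^2/4\rfloor+w_0,\qquad w_0=O(1).
\]

Suppose that $h<H$. Then the large summands are $\tau[H]$ and $\tau'[h]$, both of rank $2$, and $\tau[H]$ is not anchored. The summand that Theorem \ref{T:gap} provides for $\tau[H]$ has size at least $H-2\sqrt N$, so it is $\tau'[h]$. Thus $H-h\leq a(\tau)+a(\tau')\leq4$. If $H$ is odd, then $\tau$ is orthogonal, hence dihedral, and $a(\tau)=1$. So in all cases, including $h=H$,
\[
h\geq H-4\quad(H\text{ even}),\qquad h\geq H-3\quad(H\text{ odd}).
\]

Write $g=4k+e$ with $0\leq e\leq3$. From $H+h\leq g$ we obtain $H\leq H_0$, where $H_0=2k+2$ if $e\leq2$ and $H_0=2k+3$ if $e=3$. If $H<H_0$, then $w(\pi)<\lfloor H_0^2/4\rfloor$ for large $g$, and we are done. So let $H=H_0$. Then $u\leq e$ if $e\leq2$, and $u=0$ if $e=3$.

The small part cannot be a single summand $\chi[2u+1]$ with $u\geq1$. Such a summand is not anchored and satisfies assumption (2) of Theorem \ref{T:gap}, while no summand is smaller. So if $u\geq1$, then $t<u$ in \eqref{E:AJ}. It follows that $w_0=0$ if $u\leq1$, and $w_0\leq1$ if $u=2$. These are the bounds in the table.
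\end{proof}

\subsection{Non-vanishing}

Suppose that sizes $b_i$ with $\sum b_i=g$ are given. Divide $\{1,\dots,g\}$ into consecutive intervals of lengths $b_i$, and let $\alpha_i$ be the sum of the end points of the $i$-th interval. Note that $\alpha_i\equiv b_i-1\pmod2$. Fix two finite places $\ell$ and $\ell'$, and a totally imaginary quadratic extension $K/F$ in which both are inert. We choose cuspidal representations $\tau_i$ of $\GL(2,\A)$, with all real components equal to $\delta_{\alpha_i}$, as follows.

If $b_i$ is even, we take $\tau_i$ with trivial central character. Its components at $\ell$ and $\ell'$ can be any prescribed discrete series of $\mathrm{PGL}(2)$ \cite{Cl}.

If $b_i$ is odd, we take the automorphic induction of a character of the compact group $\A_K^\times/K^\times\A^\times$, which is orthogonal. This character can be prescribed at $\ell$, $\ell'$ and the real places, because the product of the compact groups $K_v^\times/F_v^\times$ over these places embeds in $\A_K^\times/K^\times\A^\times$. So $\tau_i$ can be made supercuspidal at $\ell$. At $\ell'$ it can be made supercuspidal, or equal to $1\times\omega$, where $\omega$ is the unramified quadratic character.

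In our examples at most one $b_i$ is odd. We take the $\tau_{i,\ell}$ supercuspidal and pairwise distinct, and put $\chi=\prod\omega_{\tau_i}^{b_i}$. Then $\psi=\boxplus_i\tau_i[b_i]\boxplus\chi[1]$ satisfies the assumptions of Proposition \ref{P:cusp}. Its infinitesimal character is that of the trivial representation.

\begin{proof}[Proof of the lower bound in Theorem \ref{T:F}]
Take $\psi=\tau[g]\boxplus\chi[1]$. Choose the signature $(g,0)$ at one real place and $(\lfloor g/2\rfloor,\lceil g/2\rceil)$ at the others. The only summand of size at least $2$ is anchored, so the representation $\pi$ given by Proposition \ref{P:cusp} is cuspidal. It has $w(\pi)=(d-1)\lfloor g^2/4\rfloor$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{T:Q}]
Let $g=4k+e$ with $k\geq3$. We take
\[
\psi=\tau[H]\boxplus\tau'[h]\boxplus\tau''[u]\boxplus\chi[1],
\]
where $\tau''$ is omitted if $u=0$. The sizes and the components at $\ell'$ are as follows. Here $\St$ is the Steinberg representation and $\xi$ is a ramified quadratic character.
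\[
\begin{array}{c|ccc|ccc}
e&H&h&u&\tau_{\ell'}&\tau'_{\ell'}&\tau''_{\ell'}\\ \hline
0&2k+2&2k-2&0&\St&\St&\\
1&2k+2&2k-2&1&\St&\St&\text{supercuspidal}\\
2&2k+2&2k-2&2&\St&\St&\xi\otimes\St\\
3&2k+3&2k&0&1\times\omega&\St&
\end{array}
\]
At the real place we give $\tau'[h]$ the signature $(h,0)$. We give $\tau[H]$ and $\tau''[u]$ signatures $(p,q)$ with $|p-q|\leq1$. Then $w(\pi)=\lfloor H^2/4\rfloor+\lfloor u^2/4\rfloor$, which is the value in Theorem \ref{T:Q}. We will choose $\pi_{\ell'}$ so as to force cuspidality.

Let $\phi$ be obtained from $\psi_{\ell'}$ by replacing each block $\rho\boxtimes S_a\boxtimes S_b$ by $\rho\boxtimes(S_a\otimes S_b)$. It is a multiplicity free sum of orthogonal representations $\rho\boxtimes S_c$, so it is a discrete parameter. Its discrete series $\pi(\phi,\epsilon)$ are indexed by the systems of signs $\epsilon(\rho,c)$ with product $1$. In all four cases, $\phi$ contains $1\boxtimes S_{h+3}$, which comes from $\tau[H]$, and $1\boxtimes S_{h+1}$, which comes from $\tau'[h]$. Choose $\epsilon$ such that
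\begin{enumerate}
\item[(a)] $\epsilon(\rho,b+1)\neq\epsilon(\rho,b-1)$ for every block $(\rho,2,b)$ of $\psi_{\ell'}$;
\item[(b)] $\epsilon(1,h+3)\neq\epsilon(1,h+1)$.
\end{enumerate}
These conditions do not involve $\epsilon(\chi_{\ell'},1)$, which we use to make the product equal to $1$.

Let $\pi_{\ell'}$ be the Aubert dual of $\pi(\phi,\epsilon)$. All blocks of $\psi_{\ell'}$ have $a\leq b$, and by (a) the signs alternate within each block. By M\oe glin's construction of the packets with discrete diagonal restriction, this implies that $\pi_{\ell'}\in\Pi_{\psi_{\ell'}}$; see \cite{M2}, or the case $\underline l=0$ of \cite[\S\S6--7]{X2}.

If $\rho\ab^x$ is an initial letter of $\pi(\phi,\epsilon)$, then $x>0$ and $\phi$ contains $\rho\boxtimes S_{2x+1}$. If $\phi$ also contains $\rho\boxtimes S_{2x-1}$, then $\epsilon(\rho,2x+1)=\epsilon(\rho,2x-1)$ \cite{MT,X1}. The Aubert involution changes the sign of the exponent of an initial letter. Hence, by (b), neither $\ab^{-(h+2)/2}$ nor $\xi$ is an initial letter of $\pi_{\ell'}$.

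Choose members of the packets at the remaining places, and let $\pi$ be given by Proposition \ref{P:cusp}(1). Suppose that $\pi$ is not cuspidal, and consider the summand provided by part (2). It is not $\tau'[h]$, which is anchored. It is not $\tau[H]$, because in all four cases $\tau_{\ell'}\ab^{-(H-1)/2}$ embeds in a principal series whose first character is $\ab^{-(h+2)/2}$. For $e=2$ it is not $\tau''[2]$, because $\tau''_{\ell'}\ab^{-1/2}$ embeds in $\xi\times\xi\ab^{-1}$. There is no other summand of size at least $2$. Hence $\pi$ is cuspidal.
\end{proof}

\begin{rmk}
If $g\not\equiv3\pmod4$, we may replace the signature $(k+1,k+1)$ of $\tau[H]$ by $(k+2,k)$. This lowers $w(\pi)$ by one, and the proof of cuspidality is unchanged. So for large $g$ of this kind, the degrees in which some congruence subgroup of $\Sp(2g,\Z)$ has cuspidal cohomology are exactly the integers $i$ with $|i-D|\leq w_\Q(g)$.
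\end{rmk}

\end{document}
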